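\documentclass[11pt]{amsart}

\usepackage{a4wide, amsmath, amssymb, amsthm, enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{property}{Property}

\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\renewcommand{\epsilon}{\varepsilon}

\title[Uniqueness for reflected rough equations]{Uniqueness for reflected rough differential equations: a Riemann sum approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

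\begin{document}

\begin{abstract}
  In dimension two and higher, a rough differential equation with reflection can have many solutions once its driver is slightly rougher than Brownian motion. We settle the question of uniqueness in the critical, Brownian case. A deterministic property of the driver, namely a logarithmic bound on the errors of its Riemann sums, implies uniqueness for all $C^3$ vector fields in all smooth domains and all convex polyhedra. Almost every path of a continuous semimartingale has this property. In the nonsmooth domains of Lions--Sznitman and Saisho we prove uniqueness for all initial data, outside a null set which depends on the equation. This dependence cannot be removed: in a certain convex cone, almost every Brownian path admits smooth coefficients for which uniqueness fails. The same example disproves uniqueness for convex domains in the Young regime.
\end{abstract}

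\maketitle

\section{Introduction}

Stochastic differential equations with reflection were introduced by A.~Skorokhod \cite{Sko61}. Their well-posedness in several dimensions is due to H.~Tanaka \cite{Tan79} for convex domains, and to P.-L.~Lions and A.-S.~Sznitman \cite{LS84} and Y.~Saisho \cite{Sai87} for a large class of nonconvex ones. These results rest on It\^o calculus. They give uniqueness among adapted processes, and say nothing about the equation along an individual path of the noise.

Without reflection, such pathwise statements are supplied by rough path theory \cite{Lyo98,FV10,FH20}. It is therefore natural to study the \emph{reflected rough differential equation}
\begin{equation}\label{eq:RDE}
  Y_t = y + \int_0^t f(Y_s) \dd \bX_s + K_t, \qquad Y_t \in D \subset \R^m,
\end{equation}
where $\bX = (X,\X)$ is a rough path and $K$ is a path of finite variation which acts only at the boundary of $D$. Existence was proved by S.~Aida \cite{Aid15,Aid24}, for the same domains as in \cite{Sai87}; see also \cite{CMR22}. Uniqueness has turned out to be much harder. It is known for $m = 1$ \cite{DGHT19,RTT20,ALP21}, and for products of intervals in the Young regime, where $X$ has finite $p$-variation for some $p < 2$ \cite{FS15}.

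In general uniqueness is false. P.~Gassiat \cite{Gas21} found a linear equation in the half-plane which has infinitely many solutions for suitable drivers of finite $p$-variation, $p > 2$, including fractional Brownian motion with Hurst index below $1/2$. For that equation he also determined the moduli of continuity which ensure uniqueness, and found L\'evy's modulus to be critical. This left open the case of most interest: \emph{does \eqref{eq:RDE} have a unique solution when $\bX$ is a typical Brownian rough path?} To our knowledge, no answer for general vector fields has been given when $m \geq 2$, even in a half-space.

The aim of this article is to answer this question. Our starting point is an idea from model-free finance. In the portfolio theory of Allan, Cuchiero, Liu and Pr\"omel \cite{ACLP23}, which builds on \cite{PP16}, the probabilistic model is replaced by Property~(RIE), a deterministic condition on the left-point Riemann sums of the single integral $\int X \otimes \d X$. This condition then governs all controlled integrands at once. We show that uniqueness for \eqref{eq:RDE} is also governed by these Riemann sums. The difference is that the partitions are now chosen by the boundary, so that we need a weaker bound along all partitions, in place of convergence along one sequence. We call this bound Property~(LOG). Our results are as follows.

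\begin{itemize}
  \item In Theorem~\ref{thm:pathwise} we prove that Property~(LOG) implies uniqueness for every $f \in C^3$, in every smooth domain with normal or oblique reflection, and in every convex polyhedron with normal reflection. No probability is involved. Almost every path of a continuous semimartingale satisfies (LOG), so one null set serves for all such domains, coefficients and initial data.
  \item In Theorem~\ref{thm:general} we treat the general domains of \cite{Sai87}. For a continuous semimartingale driver and fixed $f$ and $D$, almost surely \eqref{eq:RDE} has exactly one solution for every initial time and position. The solution map is then continuous at almost every driving rough path (Corollary~\ref{cor:continuity}).
  \item In Theorem~\ref{thm:cone} we show that the null set in the second result must depend on $f$, already in a convex cone. The example also shows that uniqueness in convex domains fails for drivers of any H\"older exponent below one.
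\end{itemize}

To see why Riemann sums appear, consider two solutions in a half-space. Their difference solves a linear equation, except that the boundary pushes its normal component towards zero. Suppose this component were reset to zero at the points of a partition. On each interval $[u,v]$ the tangential component would then pick up a term linear in $\X_{u,v}$, which is the error of the left-point rule on $[u,v]$. We show that resetting at about $1/\epsilon$ Poisson times reproduces the true dynamics on average, up to a positive power of $\epsilon$. A total error which is a small multiple of $\log(1/\epsilon)$ can therefore be absorbed.

Two further ingredients have precedents. Products of projections are familiar from the derivatives of reflected flows \cite{And09,Bur09}. The last step in the proof of Theorem~\ref{thm:general} follows A.~Shaposhnikov's approach \cite{Sha16} to path-by-path uniqueness, a notion due to A.~Davie \cite{Dav07,Dav11}. We do not treat drivers with jumps, or oblique reflection at corners.

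\medskip

\noindent\textbf{Outline:} Section~\ref{sec:prelim} fixes the setting and introduces Property~(LOG). Section~\ref{sec:pathwise} contains the deterministic uniqueness theorem, and Section~\ref{sec:general} the result for general domains. The counterexample is built in Section~\ref{sec:cone}. Appendices~\ref{app:proj} and~\ref{app:apriori} prove two auxiliary lemmas of a classical nature.

\section{Rough integration for reflected equations}\label{sec:prelim}

We begin with the facts about rough paths that we need, and refer to \cite{FV10,FH20} and \cite[Section~2 and Appendix~A]{ACLP23} for details.

\subsection{Basic notation}

We write $X_{s,t} := X_t - X_s$, and $\|\cdot\|_{p,[s,t]}$ for the $p$-variation over $[s,t]$ of a path or of a two-parameter function. Matrices acting on $\R^m$ carry the operator norm, and $I$ is the identity. A \emph{control} is a continuous superadditive function $w(s,t) \geq 0$ which vanishes for $s = t$. The constants $c, C > 0$ may change from line to line.

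Let $p \in (2,3)$. A \emph{$p$-rough path} $\bX = (X,\X)$ on $[0,T]$ consists of a continuous $\R^d$-valued path $X$ and a continuous $\R^{d \times d}$-valued function $\X$, such that $\X_{s,t} = \X_{s,u} + \X_{u,t} + X_{s,u} \otimes X_{u,t}$ and the control
\begin{equation*}
  \omega(s,t) := \|X\|_{p,[s,t]}^p + \|\X\|_{p/2,[s,t]}^{p/2}
\end{equation*}
is finite. We do not assume that $\bX$ is geometric. A continuous path $F$ is \emph{controlled}, with derivative $F'$, if $F'$ is continuous with finite $p$-variation and $R^F_{s,t} := F_{s,t} - F'_s X_{s,t}$ has finite $p/2$-variation. Controlled paths are stable under $C^2$ maps, and their rough integrals satisfy
\begin{equation}\label{eq:sewing}
  \bigg|\int_s^t F \dd \bX - F_s X_{s,t} - F'_s \X_{s,t}\bigg| \leq C\big(\|R^F\|_{p/2,[s,t]} \|X\|_{p,[s,t]} + \|F'\|_{p,[s,t]} \|\X\|_{p/2,[s,t]}\big).
\end{equation}

\begin{definition}
  A continuous path $F$ is \emph{regular} if there are a controlled path $F'$, a control $w$ and a constant $C$ such that
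  \begin{equation*}
    |F_{s,t} - F'_s X_{s,t}| \leq C\big(|X_{s,t}|^2 + |\X_{s,t}|\big) + w(s,t) \qquad \text{for all} \quad s \leq t.
  \end{equation*}
\end{definition}

Regular paths are controlled. The right-hand side of \eqref{eq:sewing} is at most $w^{3/p}$ for some control $w$, and $w^{3/p}$ is again a control. Hence the sum of a rough integral and a continuous path of finite variation is regular. By Taylor's formula, a $C^3$ function $g$ of a regular path $F$ is regular, with derivative $\D g(F) F'$.

\subsection{Riemann sums and Property (LOG)}\label{subsec:LOG}

For a partition $\cP$ of $[s,t]$ we have
\begin{equation}\label{eq:defect}
  \X_{s,t} - \sum_{[u,v] \in \cP} X_{s,u} \otimes X_{u,v} = \sum_{[u,v] \in \cP} \X_{u,v}.
\end{equation}
Property~(RIE) requires that this error vanishes along a given sequence of partitions, subject to a uniform variation bound. It implies that the rough integral of every controlled path is the limit of its left-point Riemann sums along that sequence \cite[Theorem~2.12]{ACLP23}. The It\^o lift $\X_{s,t} = \int_s^t X_{s,u} \otimes \d X_u$ of a continuous semimartingale is almost surely a $p$-rough path for every $p \in (2,3)$, and satisfies (RIE) along suitable partitions made of stopping times \cite{PP16,ALP24}. Consequently, \emph{the rough and It\^o integrals of an adapted controlled process agree almost surely}.

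For uniqueness we have to bound the terms in \eqref{eq:defect} along arbitrary partitions. Let
\begin{equation*}
  E_N(s,t) := \sup_{\cP} \sum_{[u,v] \in \cP} \big(|X_{u,v}|^2 + |\X_{u,v}|\big),
\end{equation*}
where $\cP$ runs over the partitions of $[s,t]$ into at most $N$ intervals.

\begin{property}[\textbf{LOG}]
  For every $s \in [0,T)$,
  \begin{equation*}
    \lim_{t \downarrow s} \, \limsup_{N \to \infty} \frac{E_N(s,t)}{\log N} = 0.
  \end{equation*}
\end{property}

This property is invariant under reparametrization. It clearly holds if $\|X\|_{2,[0,T]} + \|\X\|_{1,[0,T]} < \infty$, and so throughout the Young regime.

\begin{lemma}\label{lem:LOG}
  Property~\textup{(LOG)} holds if $\bX$ has L\'evy's modulus of continuity, that is, if
  \begin{equation}\label{eq:Levy}
    |X_{s,t}|^2 + |\X_{s,t}| \leq C (t - s) \log\Big(e + \frac{1}{t - s}\Big) \qquad \text{for all} \quad s < t.
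  \end{equation}
  It holds almost surely for the It\^o and Stratonovich lifts of any continuous semimartingale.
\end{lemma}

\begin{proof}
  The function $x \mapsto x \log(e + 1/x)$ is concave, so \eqref{eq:Levy} gives $E_N(s,t) \leq C(t - s) \log(e + N/(t - s))$. This implies (LOG).

  Let $X$ be a continuous semimartingale, extended as a constant after time $T$. Change time by the inverse of the sum of $t$, the trace of $[X]_t$ and the total variation of the drift up to $t$. We may then assume that
  \begin{equation}\label{eq:clock}
    \text{$[X]$ and the drift of $X$ are Lipschitz continuous, with a deterministic constant.}
  \end{equation}
  The constant in the Burkholder--Davis--Gundy inequality for continuous martingales is $O(\sqrt{q})$ in $L^q$. On bounded intervals, for $q \geq 2$ and for either lift, we thus have $\|X_{s,t}\|_{L^q}^2 + \|\X_{s,t}\|_{L^q} \leq Cq(t - s)$. Hence $\varrho(s,t) := \max\{|X_{s,t}|, (2|\X_{s,t}|)^{1/2}\}$ satisfies $\E \exp(c \varrho(s,t)^2/(t - s)) \leq C$. By the Borel--Cantelli lemma, almost surely $\varrho \leq C(n2^{-n})^{1/2}$ on all dyadic intervals of length $2^{-n}$, with a random $C$. Since $\varrho(s,t) \leq \varrho(s,u) + \varrho(u,t)$, dyadic chaining yields \eqref{eq:Levy}.
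\end{proof}

\subsection{Reflected equations and their linearization}

Let $D \subset \R^m$ be closed. For $y \in \partial D$ let $\cN(y)$ be a set of unit vectors, the directions of reflection. Let $f \colon \R^m \to \R^{m \times d}$ be of class $C^3$. A drift is included by taking time as a component of $X$.

\begin{definition}
  A \emph{solution} of \eqref{eq:RDE} is a pair of continuous paths $(Y,K)$ satisfying \eqref{eq:RDE}, such that $Y$ is controlled with $Y' = f(Y)$, $K$ has finite variation, and $\d K_t = n_t \dd |K|_t$, where $Y_t \in \partial D$ and $n_t \in \cN(Y_t)$ for $\d |K|$-almost every $t$.
\end{definition}

The path $Y$ determines $K$. It is also regular, so the notion of solution does not depend on which admissible $p$ is used. For two solutions $(Y,K)$ and $(\tilde{Y},\tilde{K})$ we always write
\begin{equation*}
  \Delta := Y - \tilde{Y}, \qquad A := \int_0^1 \D f(\tilde{Y} + \lambda \Delta) \dd \lambda,
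\end{equation*}
and regard $A_t$ as a linear map from $\R^d$ to $\R^{m \times m}$. Being a $C^2$ function of $(Y,\tilde{Y})$, the path $A$ is controlled. The identity $f(Y) - f(\tilde{Y}) = A\Delta$ holds as an identity of controlled paths, so that
\begin{equation}\label{eq:difference}
  \Delta_t = \Delta_0 + \int_0^t A \Delta \dd \bX + K_t - \tilde{K}_t.
\end{equation}

Given any such controlled path $A$ and a continuous matrix-valued path $B$ of finite variation, the linear equation
\begin{equation}\label{eq:linear}
  U_t = I + \int_0^t A U \dd \bX + \int_0^t (\d B)\, U, \qquad U' = AU,
\end{equation}
has a unique solution, and $U_t$ is invertible. This is the standard theory of linear rough equations, applied to the canonical lift of $\int A \dd \bX + B$. Note that $U$ is regular.

\begin{lemma}\label{lem:Duhamel}
  Let $H$ be continuous with finite variation. If $\Delta$ is controlled with $\Delta' = A\Delta$ and $\d \Delta = A \Delta \dd \bX + (\d B) \Delta + \d H$, then
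  \begin{equation*}
    \Delta_t = U_t \bigg(\Delta_0 + \int_0^t U_s^{-1} \dd H_s\bigg).
  \end{equation*}
\end{lemma}

\begin{proof}
  Write $\approx$ for equality up to terms whose absolute sums over partitions vanish with the mesh. By \eqref{eq:sewing} there is a matrix $M_{s,t}$, formed from $A_s$, $A'_s$, $X_{s,t}$, $\X_{s,t}$ and $B_{s,t}$, such that $U_t \approx M_{s,t} U_s$ and $\Delta_t \approx M_{s,t} \Delta_s + H_{s,t}$. Hence
  \begin{equation*}
    U_t^{-1} \Delta_t - U_s^{-1} \Delta_s = U_t^{-1}(\Delta_t - U_t U_s^{-1} \Delta_s) \approx U_t^{-1} H_{s,t},
  \end{equation*}
  and we sum over partitions.
\end{proof}

\section{Pathwise uniqueness in smooth domains and polyhedra}\label{sec:pathwise}

In this section the driver is deterministic. We first estimate linear flows which are interrupted by projections, and then express the difference of two solutions as an average of such flows.

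\subsection{Linear flows interrupted by projections}\label{subsec:proj}

Fix unit vectors $n_1, \ldots, n_r \in \R^m$, and let $P_i := I - n_i n_i^\top$. To a \emph{word} $(i_1, \ldots, i_N)$ we associate
\begin{equation*}
  W := P_{i_N} \cdots P_{i_1}, \qquad L := \{n_{i_1}, \ldots, n_{i_N}\}^\perp,
\end{equation*}
and the orthogonal projection $\Pi_L$ onto $L$. Note that $W \Pi_L = \Pi_L W = \Pi_L$. The \emph{rank} of the word is the codimension of $L$.

A word of rank $k \geq 1$ splits into \emph{blocks} as follows: starting from the first letter, close the current block as soon as it has rank $k$. Each closed block is a word of rank $k - 1$ followed by one letter, and has the same space $L$ as the whole word. There remains a final block, possibly empty, of rank less than $k$.

The next lemma is classical, cf.~\cite{AA65,Mes96}. A proof is given in Appendix~\ref{app:proj}.

\begin{lemma}\label{lem:proj}
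  There are $\lambda < 1$ and $C$, depending only on $n_1, \ldots, n_r$, such that for every word:
  \begin{enumerate}[(i)]
    \item $|W - \Pi_L| \leq \lambda$;
    \item if $z_0 = 0$ and $z_j = P_{i_j} z_{j-1} + c_j n_{i_j}$ with $|c_j| \leq 1$, then $|z_N| \leq C$.
  \end{enumerate}
\end{lemma}

Now let $U$ be any regular path of invertible matrices, and set $\Phi_{t,s} := U_t U_s^{-1}$. Given a word and times $\tau_0 \leq \cdots \leq \tau_N$, we consider the product
\begin{equation*}
  G := P_{i_N} \Phi_{\tau_N,\tau_{N-1}} \cdots P_{i_1} \Phi_{\tau_1,\tau_0}.
\end{equation*}
Estimating each factor separately would produce the sum of the increments $|X_{\tau_{j-1},\tau_j}|$ in the exponent. The following estimate shows that only second order terms accumulate.

\begin{lemma}\label{lem:product}
  There is a constant $C$, independent of the word and of the times, such that
  \begin{equation*}
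    |G| \leq C \exp\big(C E_N(\tau_0,\tau_N)\big).
  \end{equation*}
\end{lemma}

\begin{proof}
  \textit{Step~1.} In this proof let $A := U' U^{-1}$, which is a controlled path. For each of the finitely many spaces $L$, let $\Psi^L$ solve \eqref{eq:linear} with coefficient $\Pi_L A \Pi_L$ and $B = 0$. The matrices $\Psi^L_{t,s} := \Psi^L_t (\Psi^L_s)^{-1}$ are uniformly bounded and multiplicative in $(s,t)$. Since $U$ and the $\Psi^L$ are regular, there is a control $w$ such that, with $q(s,t) := |X_{s,t}|^2 + |\X_{s,t}| + w(s,t)$,
  \begin{equation*}
    \Phi_{t,s} = I + A_s X_{s,t} + O(q(s,t)), \qquad \Psi^L_{t,s} = I + \Pi_L (A_s X_{s,t}) \Pi_L + O(q(s,t)).
  \end{equation*}
  In particular, $\Phi_{t,s} - I$ and $\Psi^L_{t,s} - I$ are $O(q(s,t)^{1/2})$, and
  \begin{equation}\label{eq:compress}
    \Pi_L \Phi_{t,s} \Pi_L = \Psi^L_{t,s} \Pi_L + O(q(s,t)).
  \end{equation}
  Let $\Theta$ be the maximum of $\sum_{[u,v] \in \cP} q(u,v)$ over the partitions $\cP$ of $[\tau_0,\tau_N]$ with points among the $\tau_j$. A subword $(i_{a+1}, \ldots, i_b)$ carries the times $\tau_a, \ldots, \tau_b$, and $\Theta$ is superadditive over consecutive subwords.

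  \textit{Step~2.} We claim that there is a $c > 0$ such that, whenever $\Theta \leq c$,
  \begin{equation}\label{eq:claim}
    G = W + O(\Theta^{1/2}), \qquad \Pi_L (G - \Phi_{\tau_N,\tau_0}) \Pi_L = O(\Theta).
  \end{equation}
  We argue by induction on the rank, the empty word being trivial. Note that the second estimate persists when $L$ is replaced by a subspace.

  Take a word of rank $k \geq 1$ with space $L$. We first check that each of its blocks satisfies \eqref{eq:claim} for this $L$. For the final block this is the induction hypothesis. For a closed block the product has the form $P \Phi \bar{G}$, where $\bar{G}$ belongs to a word of rank $k - 1$, and the first estimate is immediate. Let $\bar{\Phi}$ be the uninterrupted flow over the time interval of $\bar{G}$. Since $\Pi_L P = \Pi_L$,
  \begin{equation*}
    \Pi_L (P \Phi \bar{G} - \Phi \bar{\Phi}) \Pi_L = \Pi_L (\bar{G} - \bar{\Phi}) \Pi_L + \Pi_L (\Phi - I)(\bar{G} - \bar{\Phi}) \Pi_L.
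  \end{equation*}
  With $\Theta$ taken over the block, the first term is $O(\Theta)$ by induction. So is the second, since $\bar{G} \Pi_L$ and $\bar{\Phi} \Pi_L$ both equal $\Pi_L + O(\Theta^{1/2})$.

  Number the blocks $1, \ldots, M$. Let $G_j$, $W_j$ and $\Theta_j$ belong to the $j$th block, and let $\Psi_j$ be the flow $\Psi^L$ over its time interval. For $v \in \R^m$, decompose $G_j \cdots G_1 v = x_j + y_j$ with $x_j \in L$ and $y_j \in L^\perp$, and let $\mu := \max_{0 \leq j \leq M} |x_j + y_j|$. By \eqref{eq:claim} for the blocks, and by \eqref{eq:compress},
  \begin{equation*}
    y_j = W_j y_{j-1} + O(\Theta_j^{1/2} \mu), \qquad x_j = \Psi_j x_{j-1} + O\big(\Theta_j \mu + \Theta_j^{1/2} |y_{j-1}|\big).
  \end{equation*}
  By Lemma~\ref{lem:proj}, the norm of $W_j$ on $L^\perp$ is at most $\lambda$ for $j < M$, and it is at most one for $j = M$. Since $\sum_j \Theta_j \leq \Theta$, the first recursion and Young's convolution inequality give
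  \begin{equation*}
    y_j = W_j \cdots W_1 y_0 + O(\Theta^{1/2} \mu), \qquad \bigg(\sum_{j < M} |y_j|^2\bigg)^{1/2} \leq C\big(|y_0| + \Theta^{1/2} \mu\big).
  \end{equation*}
  Products of consecutive $\Psi_j$ are uniformly bounded. The second recursion and the Cauchy--Schwarz inequality therefore give
  \begin{equation*}
    x_j = \Psi_j \cdots \Psi_1 x_0 + O\big(\Theta \mu + \Theta^{1/2} |y_0|\big).
  \end{equation*}
  Thus $\mu \leq C|v| + C\Theta^{1/2} \mu$, and so $\mu \leq C|v|$ after decreasing $c$. Now take $j = M$. As $Wv = x_0 + Wy_0$, we obtain the first estimate in \eqref{eq:claim}. For $v \in L$ we have $y_0 = 0$, and \eqref{eq:compress} yields the second. The induction ends after at most $m$ steps.

  \textit{Step~3.} Split an arbitrary word into groups, closing the current group as soon as its value of $\Theta$ exceeds $c$. There are at most $1 + \Theta/c$ groups. Each is a word to which \eqref{eq:claim} applies, followed by at most one letter, so its product has norm at most $C$. Hence $|G| \leq C^{1 + \Theta/c}$. Finally, $\Theta \leq E_N(\tau_0,\tau_N) + w(0,T)$.
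\end{proof}

\subsection{Reflection as random resetting}

The only information about the boundary which we use is a sign condition.

\begin{proposition}\label{prop:linear}
  Suppose that $\bX$ satisfies \textup{(LOG)}. Let $U$ be a regular path of invertible matrices, let $k^1, \ldots, k^r$ be continuous real paths of finite variation, and set
  \begin{equation*}
    \Delta_t := U_t \sum_{i=1}^r \int_0^t U_s^{-1} n_i \dd k^i_s.
  \end{equation*}
  If the measures $(n_i \cdot \Delta) \dd k^i$ are all nonpositive, then $\Delta = 0$ on $[0,h]$ for some $h > 0$.
\end{proposition}

\begin{proof}
  Fix $\epsilon \in (0,1)$, write $\d k^i = \sigma^i \dd |k^i|$ with a Borel function $\sigma^i$ taking values $\pm 1$, and define the finite atomless measures
  \begin{equation*}
    \d a^i := \frac{\d |k^i|}{|n_i \cdot \Delta| + \epsilon}.
  \end{equation*}
  The sign condition says that $\sigma^i |n_i \cdot \Delta| = -n_i \cdot \Delta$ holds $\d |k^i|$-almost everywhere. Therefore $\d k^i = (\epsilon \sigma^i - n_i \cdot \Delta) \dd a^i$, and $V := U^{-1} \Delta$ solves
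  \begin{equation}\label{eq:affine}
    V_t = \sum_{i=1}^r \int_0^t \big(T^i_s(V_s) - V_s\big) \dd a^i_s, \qquad T^i_s(v) := U_s^{-1}\big(P_i U_s v + \epsilon \sigma^i_s n_i\big).
  \end{equation}

  On an auxiliary probability space take independent Poisson point processes with intensities $a^1, \ldots, a^r$. Let $\hat{V}$ be the piecewise constant process which starts at $0$ and jumps from $v$ to $T^i_s(v)$ at each point $s$ of the $i$th process. It grows at most exponentially in the number of points, and so is integrable. Since the maps $T^i_s$ are affine, the compensation formula shows that $\E \hat{V}$ also solves \eqref{eq:affine}. By Gronwall's lemma, $V = \E \hat{V}$.

  Let $t \leq h$. Let $\tau_1 < \cdots < \tau_N$ be the Poisson points in $(0,t]$, with labels $i_1, \ldots, i_N$. Set $\tau_0 := 0$ and $\Phi_j := \Phi_{\tau_j,\tau_{j-1}}$. We have shown that
  \begin{equation*}
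    \Delta_t = \E[\Phi_{t,\tau_N} v_N], \qquad \text{where} \quad v_0 = 0, \quad v_j = P_{i_j} \Phi_j v_{j-1} + \epsilon \sigma^{i_j}_{\tau_j} n_{i_j}.
  \end{equation*}
  Let $z_j$ solve the same recursion with $I$ in place of $\Phi_j$. Then $|z_j| \leq C\epsilon$ by Lemma~\ref{lem:proj}, and
  \begin{equation*}
    v_j - z_j = P_{i_j} \Phi_j (v_{j-1} - z_{j-1}) + P_{i_j} (\Phi_j - I) z_{j-1}.
  \end{equation*}
  Since $U$ has finite $p$-variation, H\"older's inequality gives $\sum_j |\Phi_j - I| \leq C N^{1 - 1/p}$. Solving the last recursion and applying Lemma~\ref{lem:product}, we obtain
  \begin{equation*}
    |v_N| \leq C \epsilon (1 + N)^{1 - 1/p} \exp\big(C E_{N+2}(0,h)\big),
  \end{equation*}
  where $C$ depends neither on $\epsilon$ nor on $h$. By (LOG) we can fix $h > 0$ such that, for all $N$, the exponential is at most a constant times $(1 + N)^{1/(2p)}$. As $\E N \leq C/\epsilon$, Jensen's inequality yields
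  \begin{equation*}
    |\Delta_t| \leq C \epsilon (1 + \E N)^{1 - 1/(2p)} \leq C \epsilon^{1/(2p)}.
  \end{equation*}
  It remains to let $\epsilon \to 0$.
\end{proof}

\subsection{The uniqueness theorem}

We can now prove our first main result.

\begin{theorem}\label{thm:pathwise}
  Let $\bX$ be a $p$-rough path which satisfies \textup{(LOG)}, and let $f \in C^3$. Assume one of the following.
  \begin{enumerate}[(i)]
    \item $D = \{y : n_i \cdot y \geq c_i \text{ for } i = 1, \ldots, r\}$, and $\cN(y)$ consists of the unit vectors in the convex cone generated by those $n_i$ for which $n_i \cdot y = c_i$.
    \item $D = \{\varphi \geq 0\}$ and $\cN(y) = \{\gamma(y)/|\gamma(y)|\}$, where $\varphi \in C^4(\R^m;\R)$, $\gamma \in C^3(\R^m;\R^m)$ and $\nabla \varphi \cdot \gamma > 0$ on $\{\varphi = 0\}$.
  \end{enumerate}
  Then \eqref{eq:RDE} has at most one solution, for every initial time and every initial position.
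\end{theorem}

\begin{proof}
  Consider the last time up to which two solutions agree, and take it as the origin. It suffices to show that $\Delta_0 = 0$ implies $\Delta = 0$ on some interval $[0,h]$.

  \emph{Part~(i):} By Carath\'eodory's theorem, each vector in $\cN(y)$ is a nonnegative combination of linearly independent $n_i$ with $n_i \cdot y = c_i$. There are finitely many such families, so the coefficients are bounded, and choosing the first suitable family makes them measurable. Hence $K = \sum_i n_i \ell^i$, where $\ell^i$ is continuous, nondecreasing, and increases only when $n_i \cdot Y = c_i$. At such times $n_i \cdot \Delta \leq 0$. Likewise $\tilde{K} = \sum_i n_i \tilde{\ell}^i$, and $n_i \cdot \Delta \geq 0$ when $\tilde{\ell}^i$ increases. By \eqref{eq:difference} and Lemma~\ref{lem:Duhamel} with $B = 0$, Proposition~\ref{prop:linear} applies with $k^i := \ell^i - \tilde{\ell}^i$.

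  \emph{Part~(ii):} We have $\d K = \gamma(Y) \dd \ell$ and $\d \tilde{K} = \gamma(\tilde{Y}) \dd \tilde{\ell}$, where $\ell$ and $\tilde{\ell}$ are continuous and nondecreasing, and increase only when $\varphi(Y) = 0$ and $\varphi(\tilde{Y}) = 0$ respectively. Then
  \begin{equation*}
    \d(K - \tilde{K}) = (\d B) \Delta + \gamma(Y) \dd(\ell - \tilde{\ell}), \qquad \d B := \bigg(\int_0^1 \D \gamma(\tilde{Y} + \lambda \Delta) \dd \lambda\bigg) \d \tilde{\ell}.
  \end{equation*}
  By Lemma~\ref{lem:Duhamel}, $\Delta_t = U_t \int_0^t U^{-1} \gamma(Y) \dd(\ell - \tilde{\ell})$. This settles the case $\varphi(Y_0) > 0$, so suppose that $\varphi(Y_0) = 0$. Set
  \begin{equation*}
    \nu := \int_0^1 \nabla \varphi(\tilde{Y} + \lambda \Delta) \dd \lambda, \qquad g := \nu \cdot \gamma(Y),
  \end{equation*}
  so that $\nu \cdot \Delta = \varphi(Y) - \varphi(\tilde{Y})$ and $g_0 > 0$. Fix a unit vector $n$ and a linear map $S \colon \R^m \to n^\perp$ which is injective on $\nu_0^\perp$, and define
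  \begin{equation*}
    Q := n \nu^\top + S\big(I - g^{-1} \gamma(Y) \nu^\top\big).
  \end{equation*}
  Then $Q \gamma(Y) = gn$ and $n^\top Q = \nu^\top$. If $Q_0 v = 0$, then $\nu_0 \cdot v = 0$ and $Sv = 0$, so $Q_0$ is invertible. We restrict to an initial interval on which $g > 0$ and $Q$ is invertible. There $Q$ is a $C^3$ function of $(Y,\tilde{Y})$, and hence $\bar{U} := QU$ is regular. With $\d k := g \dd(\ell - \tilde{\ell})$ we find that
  \begin{equation*}
    Q_t \Delta_t = \bar{U}_t \int_0^t \bar{U}_s^{-1} n \dd k_s, \qquad (n \cdot Q\Delta) \dd k = -g \varphi(\tilde{Y}) \dd \ell - g \varphi(Y) \dd \tilde{\ell} \leq 0.
  \end{equation*}
  Proposition~\ref{prop:linear} with $r = 1$ completes the proof.
\end{proof}

\begin{remark}
  By Lemma~\ref{lem:LOG}, the theorem applies to almost every path of a continuous semimartingale. The domain, the coefficients and the initial data may be chosen after the whole path has been seen. By \cite{Gas21}, the power of the logarithm in \eqref{eq:Levy} cannot be increased, even in a half-plane.
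\end{remark}

\section{General domains in probabilistic models}\label{sec:general}

In a general convex domain the normals need not vary smoothly or range over a finite set, and the preceding argument does not apply. We shall instead prove a deterministic bound on how fast two solutions can separate, and combine it with the stability of adapted solutions.

\subsection{The domains}

Throughout this section $D$ is the closure of a connected open set, and the reflection is normal. That is, $\cN(x)$ is the set of unit vectors $n$ such that, for some $\rho > 0$, the open ball with centre $x - \rho n$ and radius $\rho$ does not meet $D$. We impose conditions (A) and (B) of \cite{Sai87}.

\begin{assumption}\label{ass:domain}
  The function $f$ is bounded, together with its derivatives up to order three. There are constants $c_0, \beta, \delta > 0$ such that, for every $x \in \partial D$:
  \begin{enumerate}
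    \item[(A)] $\cN(x) \neq \emptyset$, and $(x - y) \cdot n \leq c_0 |x - y|^2$ for all $y \in D$ and $n \in \cN(x)$;
    \item[(B)] there is a unit vector $l_x$ such that $l_x \cdot n \geq \beta$ whenever $n \in \cN(y)$, $y \in \partial D$ and $|y - x| < \delta$.
  \end{enumerate}
\end{assumption}

Conditions (A) and (B) hold for bounded smooth domains, and for convex polyhedra and compact convex sets with nonempty interior. We use two known facts. First, for every continuous path $Z$ starting in $D$, the Skorokhod problem $Y = Z + K$ has a unique solution, and $Z \mapsto Y$ is continuous in the uniform norm \cite{Sai87}. Second, a reflected It\^o equation in $D$ with bounded Lipschitz coefficients, driven by a continuous semimartingale, has a unique adapted solution \cite{Sai87,Slo93}.

We also need an a priori estimate of the kind obtained in \cite{Aid15,Aid24}. It is proved in Appendix~\ref{app:apriori}.

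\begin{lemma}\label{lem:apriori}
  There are $c, C > 0$, depending only on $D$, $f$ and $p$, such that every solution of \eqref{eq:RDE} satisfies
  \begin{equation*}
    \|R^Y\|_{p/2,[s,t]} + \|K\|_{1,[s,t]} \leq C \omega(s,t)^{1/p} \qquad \text{whenever} \quad \omega(s,t) \leq c.
  \end{equation*}
\end{lemma}

\begin{lemma}\label{lem:compact}
  Suppose that $\|X^j - X\|_{p,[0,T]} + \|\X^j - \X\|_{p/2,[0,T]} \to 0$, and let $Y^j$ be solutions driven by $\bX^j$ with $Y^j_0 \to y$. Then a subsequence of $(Y^j)$ converges uniformly to a solution driven by $\bX$ and started at $y$.
\end{lemma}

\begin{proof}
  By Lemma~\ref{lem:apriori}, the $Y^j$ are equicontinuous, and the norms $\|Y^j\|_{p,[0,T]}$ and $\|R^{Y^j}\|_{p/2,[0,T]}$ are bounded. A subsequence thus converges uniformly to a path $Y$ which is controlled with $Y' = f(Y)$. By interpolation, the paths and their remainders converge in $p'$-variation and $p'/2$-variation for $p' \in (p,3)$. Hence $\int f(Y^j) \dd \bX^j \to \int f(Y) \dd \bX$ uniformly, and we conclude by the continuity of the Skorokhod map.
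\end{proof}

\subsection{Solutions separate slowly}

The point of the next estimate is that its exponent exceeds one when $p$ is close to $2$.

\begin{proposition}\label{prop:gap}
  Let $\chi := \frac{1}{p} + \frac{1}{p-1}$. There are $c, C > 0$, depending only on $D$, $f$ and $p$, such that any two solutions on $[s,t]$ satisfy
  \begin{equation*}
    |\Delta_t| \leq C\big(|\Delta_s| + \omega(s,t)^{\chi}\big) \qquad \text{whenever} \quad \omega(s,t) \leq c.
  \end{equation*}
\end{proposition}

\begin{proof}
  Let $h := \omega(s,t)$, which we may assume to lie in $(0,1]$, and set
  \begin{equation*}
    N := \lceil h^{-1/(p-1)} \rceil, \qquad \eta := (h/N)^{1/p}.
  \end{equation*}
  Then $\eta \leq h^{1/(p-1)}$ and $N\eta \leq 2$. Divide $[s,t]$ into at most $N$ intervals $[u,v]$ with $\omega(u,v) \leq h/N$. Let $\d \kappa := \d |K| + \d |\tilde{K}|$, and let $U$ solve \eqref{eq:linear} with $B = 0$, started at time $s$.

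  By Lemma~\ref{lem:apriori}, the controlled path norm of $A$ on $[s,t]$ is at most $C$. The usual local estimate for \eqref{eq:linear} then shows that, for $c$ small, $\Phi := U U_u^{-1}$ and its inverse lie within $C\eta$ of $I$ on $[u,v]$. By Lemma~\ref{lem:Duhamel}, the path $V := \Phi^{-1} \Delta$ has finite variation, with $\d V = \Phi^{-1} \dd(K - \tilde{K})$. Condition (A) gives
  \begin{equation}\label{eq:monotone}
    \Delta \cdot \d(K - \tilde{K}) \leq c_0 |\Delta|^2 \dd \kappa.
  \end{equation}
  Therefore, on $[u,v]$,
  \begin{equation*}
    \tfrac{1}{2} \dd |V|^2 = \Phi^{-1} \Delta \cdot \Phi^{-1} \dd(K - \tilde{K}) \leq C\big(|V|^2 + \eta |V|\big) \dd \kappa.
  \end{equation*}
  Apply Gronwall's lemma to $(|V|^2 + \epsilon^2)^{1/2}$ and let $\epsilon \to 0$. Since $|\Delta_v| \leq (1 + C\eta)|V_v|$, this gives
  \begin{equation*}
    |\Delta_v| \leq e^{C(\eta + \kappa_{u,v})} \big(|\Delta_u| + C \eta \kappa_{u,v}\big).
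  \end{equation*}
  Iterating, we obtain $|\Delta_t| \leq e^{C(N\eta + \kappa_{s,t})}(|\Delta_s| + C \eta \kappa_{s,t})$. Finally, $\kappa_{s,t} \leq C h^{1/p}$ by Lemma~\ref{lem:apriori}.
\end{proof}

\subsection{Uniqueness and continuity of the solution map}

In the following theorem, solutions are sought for one fixed sample path. They are not required to be adapted, or even measurable as functions of that path.

\begin{theorem}\label{thm:general}
  Let Assumption~\ref{ass:domain} hold, and let $\bX$ be the It\^o or the Stratonovich lift of a continuous semimartingale. Almost surely, for every $(s,y) \in [0,T] \times D$, equation \eqref{eq:RDE} has exactly one solution on $[s,T]$ with $Y_s = y$. For fixed $(s,y)$, it agrees almost surely with the adapted solution of the corresponding reflected stochastic differential equation.
\end{theorem}

\begin{proof}
  \textit{Step~1.} We check that adapted solutions solve \eqref{eq:RDE}. Let $Y$ solve the reflected It\^o equation. Then
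  \begin{equation*}
    R^Y_{u,v} = \int_u^v \big(f(Y_t) - f(Y_u)\big) \dd X_t + K_{u,v}.
  \end{equation*}
  The integral is formed from components of the It\^o lift of the semimartingale $(f(Y),X)$, and so has finite $p/2$-variation. Thus $Y$ is controlled. By the consequence of (RIE) recalled in Section~\ref{subsec:LOG}, it solves \eqref{eq:RDE} almost surely. In the Stratonovich case, both the stochastic equation and the rough integral acquire the finite variation term $\frac{1}{2} \int (\D f f)(Y) \dd [X]$. Its coefficient is bounded and Lipschitz, and it affects neither this argument nor those below.

  Equation \eqref{eq:RDE} is invariant under time changes. To prove existence and uniqueness we may therefore assume \eqref{eq:clock} and take $T$ to be an integer. We fix $p = 9/4$, so that $\chi = 56/45 > 9/8$. By \eqref{eq:Levy}, almost surely $\omega(s,t) \leq C(t - s)$ for a random constant $C$.

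  \textit{Step~2.} Let $Y$ and $\tilde{Y}$ be adapted solutions, both defined from time $u$ on. With $\kappa$ as above, set $Z_t := e^{-2c_0 \kappa_{u,t}} |\Delta_t|^2$. By It\^o's formula, \eqref{eq:monotone} and \eqref{eq:clock}, for each $q \geq 2$ there is a deterministic $C_q$ such that $e^{-C_q t} Z_t^q$ is a nonnegative local supermartingale. Conditioning at time $u$, we get
  \begin{equation}\label{eq:Markov}
    \mathbb{P}(Z_t > h^{-1/4} Z_u) \leq e^{C_q T} h^{q/4} \qquad \text{for all} \quad t \in [u,T], \ h > 0.
  \end{equation}

  For $j \geq 1$ let $h := 2^{-j}$ and $\mathcal{T}_j := h\mathbb{Z} \cap [0,T]$. Let $D_j \subset D$ be an $h^2$-net of $D \cap \{|y| \leq j\}$ with at most $Ch^{-2m-1}$ points. For $(s,y) \in \mathcal{T}_j \times D_j$, let $Y^{s,y}$ be the adapted solution started from $y$ at time $s$. By Step~1 and Lemma~\ref{lem:apriori}, almost surely all of these solve \eqref{eq:RDE}, and the variations of their reflection terms have a common finite bound.

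  The number of pairs of such solutions, and of pairs of times in $\mathcal{T}_j$, is polynomial in $1/h$. We apply \eqref{eq:Markov} with $q$ large, and the Borel--Cantelli lemma. Almost surely, for all large $j$,
  \begin{equation}\label{eq:Lipschitz}
    |Y^{s,y}_t - Y^{s',y'}_t| \leq C h^{-1/8} |Y^{s,y}_u - Y^{s',y'}_u|
  \end{equation}
  for all $(s,y), (s',y') \in \mathcal{T}_j \times D_j$ and all $u, t \in \mathcal{T}_j$ with $\max\{s,s'\} \leq u \leq t$. Here $C$ is random but does not depend on $j$. From now on we fix a sample path with all these properties.

  \textit{Step~3.} Let $Y$ be any solution on $[s,T]$, let $t > s$ be dyadic, and let $j$ be large. Let $t_0 < \cdots < t_N = t$ be the points of $\mathcal{T}_j \cap [s,t]$, and choose $y_i \in D_j$ with $|y_i - Y_{t_i}| \leq h^2$. Proposition~\ref{prop:gap}, applied to $Y$ and $Y^{t_i,y_i}$, gives $|Y^{t_i,y_i}_{t_{i+1}} - y_{i+1}| \leq Ch^{\chi}$. By \eqref{eq:Lipschitz} with $u = t_{i+1}$,
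  \begin{equation*}
    |Y_t - Y^{t_0,y_0}_t| \leq h^2 + \sum_{i=0}^{N-1} |Y^{t_{i+1},y_{i+1}}_t - Y^{t_i,y_i}_t| \leq C h^{\chi - 9/8}.
  \end{equation*}
  Let $\tilde{Y}$ be another solution with $\tilde{Y}_s = Y_s$, and choose points $\tilde{y}_i$ in the same way. Then $|y_0 - \tilde{y}_0| \leq Ch^{\chi}$ by Proposition~\ref{prop:gap}. Using \eqref{eq:Lipschitz} once more, we find that $|Y_t - \tilde{Y}_t| \leq Ch^{\chi - 9/8}$. Letting $j \to \infty$ proves uniqueness.

  For existence, let $s < T$ and take grid points $(s_j,y_j) \to (s,y)$ with $s_j \geq s$. Extend $Y^{s_j,y_j}$ as a constant to $[s,s_j]$. It then solves the equation whose driver is $\bX$ frozen on $[s,s_j]$, and Lemma~\ref{lem:compact} applies.
\end{proof}

\begin{remark}
  The uniqueness assertion extends to every closed convex set with nonempty interior, by intersecting it with balls of large integer radius.
\end{remark}

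\begin{corollary}\label{cor:continuity}
  In the setting of Theorem~\ref{thm:general}, the following holds almost surely. Whenever $\bX^j \to \bX$ as in Lemma~\ref{lem:compact}, and $Y^j$ are solutions driven by $\bX^j$ with $Y^j_0 \to y$, the paths $Y^j$ converge uniformly to the solution driven by $\bX$ and started at $y$.
\end{corollary}

\begin{proof}
  By Lemma~\ref{lem:compact} and uniqueness, every subsequence has a further subsequence which converges to that solution.
\end{proof}

In particular, the Wong--Zakai theorem holds pathwise, for all initial positions at once, along any smooth approximations whose lifts converge. The approximations need not be adapted.

\section{Non-uniqueness in a convex cone}\label{sec:cone}

We conclude by showing that Theorem~\ref{thm:pathwise} does not extend to all convex domains. Let
\begin{equation*}
  D := \Big\{y \in \R^3 : y_3 \geq \sqrt{y_1^2 + y_2^2}\Big\}, \qquad \Lambda y := (y_3, 0, y_1), \qquad Jy := (y_1, y_2, -y_3).
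\end{equation*}
The inward normal at a boundary point $y \neq 0$ has direction $-Jy$. Since $D$ is self-dual, $\cN(0)$ consists of all unit vectors in $D$. Along the two boundary rays through $(\pm 1,0,1)$, the flow $e^{x\Lambda}$ acts as multiplication by $e^{\pm x}$. We shall use an outward drift, which keeps one solution at the apex, to move a second solution between these rays at almost no loss.

\begin{theorem}\label{thm:cone}
  Let $X \colon [0,1] \to \R$ be $\alpha$-H\"older continuous for some $\alpha > 1/3$, and give $(t,X_t)$ its canonical geometric lift. Suppose that, for some $a > 0$ and with $s_i := i^{-a}$,
  \begin{equation}\label{eq:oscillation}
    \lim_{N \to \infty} \frac{1}{\log N} \sum_{i=1}^N |X_{s_{i+1},s_i}| = \infty.
  \end{equation}
  Then there is a $b \in C^\infty([0,1] \times \R;\R^3)$ such that the equation
  \begin{equation}\label{eq:cone}
    \d Y_t = \Lambda Y_t \dd \bX_t + b(t,X_t) \dd t + \d K_t, \qquad Y_0 = 0,
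  \end{equation}
  with normal reflection in $D$, has two distinct solutions.
\end{theorem}

\begin{proof}
  \textit{Step~1.} The vector $e^{x\Lambda}(\cos\theta, \sin\theta, 1)$ lies in $\partial D$ and has length $\sqrt{2}\, e^{H(x,\theta)}$, where
  \begin{equation*}
    H(x,\theta) := \log(\cosh x + \cos\theta \sinh x).
  \end{equation*}
  Note that $H(x,0) = x$ and $H(x,\pi) = -x$. Let $\sigma_i \in \{\pm 1\}$ be the sign of $X_{s_{i+1},s_i}$, chosen arbitrarily if this increment vanishes.

  Define $\theta \colon (0,1] \to [0,\pi]$ as follows. On $[s_{i+1},s_i]$ it moves from $\arccos \sigma_{i+1}$ to $\arccos \sigma_i$ during an initial window of length $(s_i - s_{i+1}) i^{-2/\alpha}$, and is constant afterwards. For the move we rescale a fixed smooth monotone function which is constant near both ends of its domain. On the window we have $|X_t - X_{s_{i+1}}| \leq Ci^{-2}$. Define $\rho$ by $\rho_1 := 0$ and
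  \begin{equation*}
    \dot{\rho}_t := -1 - \partial_\theta H(X_{s_{i+1}},\theta_t) \dot{\theta}_t - C_1 i^{-2} |\dot{\theta}_t|, \qquad t \in [s_{i+1},s_i].
  \end{equation*}
  For $C_1$ sufficiently large,
  \begin{equation}\label{eq:loss}
    \dot{\rho}_t + \partial_\theta H(X_t,\theta_t) \dot{\theta}_t \leq -1 \qquad \text{for all} \quad t \in (0,1].
  \end{equation}
  Since $\dot{\theta}$ has constant sign on each window, $\theta$ and $\rho$ are smooth on $(0,1]$. Each of their derivatives is bounded by a constant times a power of $1/t$.

  \textit{Step~2.} The numbers $\zeta_i := \rho_{s_i} + \sigma_i X_{s_i}$ satisfy
  \begin{equation*}
    \zeta_i - \zeta_{i+1} = |X_{s_{i+1},s_i}| - (s_i - s_{i+1}) + O(i^{-2}).
  \end{equation*}
  Hence $\rho_t = -\sum_{i \leq N} |X_{s_{i+1},s_i}| + O(1)$ for $t \in [s_{N+1},s_N]$. By \eqref{eq:oscillation}, $e^{\rho_t}$ vanishes faster than every power of $t$ as $t \downarrow 0$. The function
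  \begin{equation*}
    \Gamma(t,x) := e^{\rho_t} e^{x\Lambda}(\cos\theta_t, \sin\theta_t, 1), \qquad \Gamma(0,x) := 0,
  \end{equation*}
  is therefore smooth on $[0,1] \times \R$, and all its derivatives vanish at $t = 0$. Set $Y_t := \Gamma(t,X_t)$ and $v_t := \partial_t \Gamma(t,X_t)$. By \eqref{eq:loss}, $v \cdot Y \leq -|Y|^2$. Moreover $|v_t| \leq M_t |Y_t|$ for some function of the form $M_t = Ct^{-k} \geq 2$. We define the smooth function
  \begin{equation*}
    b(t,x) := \partial_t \Gamma(t,x) + M_t^2 J \Gamma(t,x).
  \end{equation*}

  \textit{Step~3.} Since $\partial_x \Gamma = \Lambda \Gamma$, the chain rule gives $\d Y = \Lambda Y \dd \bX + v \dd t$. As $Y$ stays in $\partial D$, it solves \eqref{eq:cone} with $\d K = -M^2 JY \dd t$. On the other hand, $Y \cdot JY = 0$, so that $b = b(t,X_t)$ satisfies
  \begin{equation*}
    b \cdot Jb = v \cdot Jv + 2M^2 v \cdot Y \leq -M^2 |Y|^2, \qquad b_3 \leq M|Y| - M^2 |Y|/\sqrt{2} \leq 0.
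  \end{equation*}
  Thus $-b(t,X_t) \in D$, and the zero path solves \eqref{eq:cone} with $\d K = -b(t,X_t) \dd t$.
\end{proof}

Adding $t$ and $X_t$ as state variables, and cutting off the coefficients away from the two solutions, turns \eqref{eq:cone} into an equation of the form \eqref{eq:RDE} in the convex cone $D \times \R^2$. This equation satisfies Assumption~\ref{ass:domain}.

\begin{corollary}
  Let $X$ be a real fractional Brownian motion with Hurst index $\mathsf{H} \in [1/2,1)$. For almost every path there is a smooth, compactly supported $f$ for which \eqref{eq:RDE}, posed in $D \times \R^2$ and driven by $(t,X_t)$, has more than one solution. In particular, the null set in Theorem~\ref{thm:general} cannot be chosen independently of $f$, and uniqueness in convex domains fails for drivers of finite $p$-variation, for every $p > 1$.
\end{corollary}

\begin{proof}
  Choose $a > 0$ with $(1 + a)\mathsf{H} < 1$. The sum in \eqref{eq:oscillation} has mean at least $cN^{1 - (1 + a)\mathsf{H}}$. It is the maximum of the Gaussian variables $\sum_{i \leq N} \pm X_{s_{i+1},s_i}$, whose variances are at most one because the increments are nonnegatively correlated. Gaussian concentration and the Borel--Cantelli lemma give \eqref{eq:oscillation} almost surely.
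\end{proof}

\appendix

\section{On products of projections}\label{app:proj}

\begin{proof}[Proof of Lemma~\ref{lem:proj}]
  We use induction on the rank, together with the blocks of Section~\ref{subsec:proj}. Both assertions are trivial for the empty word. Suppose that they hold for ranks below $k$, with constants $\bar{\lambda}$ and $\bar{C}$.

  (i) A closed block has product $P_i \bar{W}$, where $\bar{W}$ belongs to a word of rank $k - 1$ with space $\bar{L}$, and $L = \bar{L} \cap n_i^\perp$. The matrix $\bar{W}$ lies in the compact set defined by
  \begin{equation*}
    \bar{W} \Pi_{\bar{L}} = \Pi_{\bar{L}} \bar{W} = \Pi_{\bar{L}}, \qquad |\bar{W} - \Pi_{\bar{L}}| \leq \bar{\lambda}.
  \end{equation*}
  For any matrix in this set, $|P_i \bar{W} v| \leq |v|$, and equality forces first $v \in \bar{L}$ and then $v \in L$. By compactness, and since there are finitely many pairs $(\bar{L},i)$, the norm of $P_i \bar{W}$ on $L^\perp$ is at most some $\lambda < 1$. A word of rank $k$ begins with a closed block, and its remaining factors have norm at most one.

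  (ii) All the $z_j$ lie in $L^\perp$. By induction, each block acts on $L^\perp$ as an affine map whose constant term has norm at most $\bar{C} + 1$. By (i), the linear part has norm at most $\lambda$ for a closed block, and at most one for the final block. Hence $|z_N| \leq (\bar{C} + 1)(1 + (1 - \lambda)^{-1})$.
\end{proof}

\section{The a priori estimate}\label{app:apriori}

\begin{proof}[Proof of Lemma~\ref{lem:apriori}]
  \textit{Step~1.} Write $Y = Z + K$, and let $z := \sup_{u \in [s,t]} |Z_{s,u}|$ and $\kappa := \|K\|_{1,[s,t]}$. Then $|Y_{s,u}| \leq z + \kappa$ on $[s,t]$. If $z + \kappa < \delta/2$, conditions (B) and (A) give
  \begin{equation*}
    \beta^2 \kappa^2 \leq |K_{s,t}|^2 = 2\int_s^t (Y_{s,u} - Z_{s,u}) \cdot \d K_u \leq 2c_0 (z + \kappa)^2 \kappa + 2z\kappa.
  \end{equation*}
  Hence $\kappa \leq Cz$ as long as $z + \kappa$ is below a constant depending only on $D$. Both $z$ and $\kappa$ are continuous and nondecreasing in $t$, and vanish for $t = s$. It follows that $\kappa \leq Cz$ whenever $z \leq c$.

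  \textit{Step~2.} Let $x := \omega(s,t)^{1/p} \leq 1$, and suppose that $\|R^Y\|_{p/2,[s,t]} \leq 1$. Then $\|Y\|_{p,[s,t]} \leq C$, and the controlled path norm of $f(Y)$ on $[s,t]$ is at most $C$. By \eqref{eq:sewing}, $z + \|R^Z\|_{p/2,[s,t]} \leq Cx$. For $x$ small, Step~1 gives $\kappa \leq Cx$, and therefore
  \begin{equation*}
    \|R^Y\|_{p/2,[s,t]} \leq \|R^Z\|_{p/2,[s,t]} + \kappa \leq Cx \leq \tfrac{1}{2}.
  \end{equation*}
  Since $\|R^Y\|_{p/2,[s,t]}$ is continuous in $t$ and vanishes for $t = s$, the supposition holds automatically when $x$ is small.
\end{proof}

\end{document}
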